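\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Rank}{rank}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

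\title{Splitting of Landau levels in the case of sign-changing and complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-zero compactly supported real potential, of any size and with any changes of sign, splits infinitely many eigenvalues off each level of the planar Landau Hamiltonian. This follows from a theorem on complex potentials: on the Riesz subspace of each level, the perturbed operator differs from the unperturbed eigenvalue by an operator of infinite rank. The results cover $L^r$-potentials with $r>1$ and $\delta$-potentials on curves. Without compact support they fail, already for smooth real potentials decaying like $|x|^{-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be the Landau Hamiltonian in $L^2(\R^2)$,
\begin{equation}
A=\Big(-\ii\partial_{x_1}+\frac{x_2}{2}\Big)^2+\Big(-\ii\partial_{x_2}-\frac{x_1}{2}\Big)^2 .
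\end{equation}
Its spectrum consists of the Landau levels $\mu_k$, and their spectral projections $P_k^0$ have infinite rank,
\begin{equation}
\sigma(A)=\{\mu_k\}_{k\in\N},\qquad \mu_k=2k-1,\qquad \Rank(P_k^0)=\infty .
\end{equation}

We study what becomes of these infinite multiplicities for the form sum
\begin{equation}
T=A+V .
\end{equation}
Here $V$ is a complex Borel measure such that, for some $C>0$ and $\kappa\in(0,1]$,
\begin{equation}\label{asm:V}
\supp V \text{ is compact},\qquad |V|(B_\rho(x))\le C\rho^\kappa,\quad x\in\R^2,\ \rho>0 .
\end{equation}
By the H\"older inequality, this includes
\begin{enumerate}[\upshape (i), wide]
\item compactly supported complex potentials $V\in L^r(\R^2)$, $1<r\le\infty$;
\item $\delta$-potentials on a compact Lipschitz curve $\Sigma$ with a complex coupling in $L^r(\Sigma)$, $1<r\le\infty$.
\end{enumerate}

Outside $\sigma(A)$, the spectrum of $T$ consists of isolated eigenvalues, see Lemma~\ref{lem:T}. We choose $r_k\in(0,1]$ so that the circle $|\lambda-\mu_k|=r_k$ does not meet $\sigma(T)$, and we put
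\begin{equation}\label{Kk.def}
P_k:=\frac1{2\pi\ii}\int_{|\lambda-\mu_k|=r_k}(\lambda-T)^{-1}\,\dd\lambda,\qquad
K_k:=(T-\mu_k)|_{\Ran(P_k)},\qquad k\in\N .
\end{equation}
For complex $V\in L^r(\R^2)$, $1<r<\infty$, Mityagin and Siegl \cite[Thm.~3.2]{MS} proved that the projections $P_k$ with large $k$, together with the Riesz projection of a bounded part of $\sigma(T)$, are similar to a complete orthogonal system. Their theorem reduces $T$ to blocks $\mu_k+K_k$ acting in infinite-dimensional spaces. It does not say whether the degeneracy is lifted inside these blocks: a priori, $K_k$ could have finite rank or even vanish.

Our main result, Theorem~\ref{thm:rank}, excludes this. Under \eqref{asm:V} alone,
\begin{equation}\label{main.intro}
V\neq0\quad\Longrightarrow\quad \Rank(K_k)=\infty\quad\text{for every } k\in\N .
\end{equation}
Consequently, if $V\ne0$ is real, or more generally if $\Im V$ has a fixed sign, then
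\begin{equation}\label{split.intro}
\text{every Landau level is an accumulation point of eigenvalues of } T,
\end{equation}
see Theorem~\ref{thm:split}. The assumption on the support cannot be dropped. In Theorem~\ref{thm:slow} we give a smooth real potential, lying in $L^r(\R^2)$ for all $r>4$, for which $K_2=0$.

We recall what is known about \eqref{split.intro}. Suppose that $V$ is bounded, compactly supported, of a fixed sign and separated from zero on an open set. Then \eqref{split.intro} is due to Raikov and Warzel \cite{RW} and to Melgaard and Rozenblum \cite{MR}. They also found the super-exponential rate of accumulation, which was refined in \cite{FP}; for $\delta$-potentials of a fixed sign see \cite{BEHL}. The proofs compare $K_k$ with Toeplitz operators through the variational principle. For sign-changing $V$, Pushnitski and Rozenblum \cite{PR} treated classes of potentials whose positive and negative parts are in a special geometric position. Klopp and Raikov \cite{KR} showed that a sign-changing compactly supported potential may keep $\mu_k$ an eigenvalue of infinite multiplicity. Thus in \eqref{main.intro} one cannot assert that $\Ker(K_k)$ is finite-dimensional. For complex potentials, sharp bounds on the size of the clusters are in \cite{Cue}.

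The closest general result concerns the first-order term of $K_k$. By Luecking's theorem \cite{Lue} and its extensions \cite{AR,Roz}, the Toeplitz operator $P_k^0VP_k^0$ has infinite rank for every bounded compactly supported $V\neq0$. This does not decide \eqref{split.intro} for a given $V$, since without a sign condition the first-order term need not dominate the others. To our knowledge, \eqref{split.intro} has been open even for real $V\in C_c^\infty(\R^2)$ and $k=1$. Our proof gives no lower bound on the rate of accumulation, and it is specific to dimension two.

The method is not perturbative. We construct an explicit family of Green functions of $A-\mu_k$ which depends on a complex parameter $\tau$ and is small, in an exponentially weighted norm, as $\tau\to\infty$. If $K_k$ has finite rank, a chain of determinants built from these Green functions terminates. Its last non-zero member is, up to a controlled factor, a product of a holomorphic and an antiholomorphic function of $\tau$, and it grows at most polynomially. This produces solutions of $(T-\mu_k)u=0$ which, after division by an exponential, are meromorphic at $\tau=\infty$. The existence of such solutions forces $V$ to satisfy an elliptic system, and unique continuation gives $V=0$.

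Several ingredients have well-known sources. Exponentially growing Green functions go back to Faddeev \cite{Fad}, and the use of their $\db$-derivative in $\tau$ is standard in planar inverse problems, cf.~\cite{Nac}. The determinant step is a nonlinear counterpart of the finite rank theorems for Toeplitz operators \cite{Lue,BR}. Terminating chains of Laplace transformations for magnetic operators were studied by Novikov and Veselov \cite{NV}, and Theorem~\ref{thm:slow} uses their mechanism.

The next example, modelled on \cite{GU}, shows why \eqref{main.intro} and not \eqref{split.intro} is the correct statement for general complex potentials.

\begin{example}
Let $V(x)=(x_1+\ii x_2)V_0(|x|)$ with $V_0\ne0$ bounded and compactly supported. Rotations commute with $A$, so the operators $A+e^{\ii\theta}V$, $\theta\in\R$, are unitarily equivalent. If $T$ had an eigenvalue $\lambda\notin\sigma(A)$, then every point of the unit circle would be an eigenvalue of the compact operator $V(A-\lambda)^{-1}$. Hence $\sigma(T)\subset\sigma(A)$. By \eqref{main.intro}, each $K_k$ is a quasinilpotent operator of infinite rank.
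\end{example}

\section{Infinite rank theorem}

\subsection{The perturbed operator $T$}

Summation over dyadic annuli in \eqref{asm:V} gives
\begin{equation}\label{Frost}
\sup_{x}\int_{B_\rho(x)}\frac{\dd|V|(y)}{|x-y|^{\eps}}\le C_\eps\rho^{\kappa-\eps},\qquad 0<\eps<\kappa,\quad \rho>0 .
\end{equation}

\begin{lemma}\label{lem:T}
Let $V$ satisfy \eqref{asm:V}. Then the form $v(f,g)=\int f\bar g\,\dd V$ is compact relative to the form of $A$, so the form sum $T$ is m-sectorial. The points of $\sigma(T)\setminus\sigma(A)$ are isolated eigenvalues of finite algebraic multiplicity, and
\begin{equation}\label{P.Fred}
P_k^0:\Ran(P_k)\to\Ran(P_k^0)\quad\text{is a Fredholm operator},\qquad k\in\N .
\end{equation}
\end{lemma}

\begin{proof}
Let $s=1-\kappa/4$. The kernel of $(1-\Delta)^{-s}$ is $\BigO(|x-y|^{-\kappa/2})$. By \eqref{Frost} and the Schur test, the restriction map $H^s(\R^2)\to L^2(|V|)$ is bounded. Since $s<1$ and $\supp V$ is compact, it is compact on $\Dom(A^{1/2})\subset H^1_{\rm loc}(\R^2)$. Thus $T$ is m-sectorial and the resolvents of $T$ and $A$ differ by a compact operator. The statement on $\sigma(T)$ follows from the analytic Fredholm theorem in the connected set $\C\setminus\sigma(A)$. Finally, $P_k-P_k^0$ is compact, so $P_k$ inverts the operator in \eqref{P.Fred} modulo compact operators.
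\end{proof}

A change of $r_k$ adds or removes finitely many finite-dimensional root subspaces. Hence the following statement does not depend on the choice of $r_k$.

\begin{theorem}\label{thm:rank}
Let $V\ne0$ satisfy \eqref{asm:V} and let $K_k$ be as in \eqref{Kk.def}. Then $\Rank(K_k)=\infty$ for every $k\in\N$.
\end{theorem}

\subsection{Complex coordinates}

We fix $k$ and write $q=k-1$. Let $z=(x_1+\ii x_2)/\sqrt2$, $\partial=\partial_z$ and $\db=\partial_{\bar z}$. Functions are identified with distributions through the area measure $\dd^2z$, and $B_\rho=\{|z|<\rho\}$. The substitution $u=e^{-|z|^2/2}U$ identifies $L^2(\R^2)$ with $\cH=L^2(\C,e^{-|z|^2}\dd^2z)$. It transforms $(A-\mu_k)/2$ and $(T-\mu_k)/2$ into
\begin{equation}
L_0=a^*a-q,\qquad L=L_0+W,\qquad a=\db,\qquad a^*=\bar z-\partial=-e^{|z|^2}\partial e^{-|z|^2}.
\end{equation}
The measure $W$ is a non-zero constant multiple of $V$; for functions, $W=V/2$. We write $WU$ for the measure $U\,\dd W$. From $[a,a^*]=1$ we get
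\begin{equation}\label{CCR}
a^qL_0=a^*a^{q+1},\qquad (a^*)^ja^j=\prod_{i=0}^{j-1}(a^*a-i).
\end{equation}
Let $P^0$ be the orthogonal projection in $\cH$ onto $\Ker(L_0)$. This space has the orthonormal basis
\begin{equation}\label{basis}
e_n=(\pi\,q!\,n!)^{-1/2}(a^*)^qz^n,\qquad n\in\N_0 .
\end{equation}
For $t,s\in\C$ we introduce
\begin{equation}
\begin{aligned}
\psi_t(z)&=(\bar z-t)^qe^{tz}, &\qquad \psi^\sharp_t(w)&=(\bar w-t)^{-q-1}e^{-tw},\\
\chi_s(z)&=(z+s)^{-q-1}e^{(z+s)\bar z}, & \chi_s^\sharp(w)&=(w+s)^qe^{-(w+s)\bar w}.
\end{aligned}
\end{equation}
Direct differentiation shows that $L_0\psi_t=0$, and that $L_0\chi_s=0$ for $z\ne-s$. Moreover, $\psi_t=(a^*)^qe^{tz}\in\Ker(L_0)$ and $\chi_s^\sharp=e^{-|w|^2}\overline{\psi_{-\bar s}}$.

\subsection{A family of Green functions}

We fix $R\ge1$ such that $\supp W\subset B_R$.

\begin{lemma}\label{lem:g}
For $|\tau|>12R$ there are kernels $g_\tau(z,w)$, defined for $z\ne w$ in $B_{3R}$, with the following properties.
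\begin{enumerate}[\upshape (i), wide]
\item We have $L_0g_\tau(\cdot,w)=\delta_w$. There are a polynomial $\ell$ with $\ell(0)=1$ and a function $h_\tau(z,w)$, real-analytic in $(z,w,\tau)$ also at $z=w$, such that
\begin{equation}\label{g.sing}
g_\tau(z,w)=-\frac1\pi e^{(z-w)\bar w}\,\ell(|z-w|^2)\log|z-w|^2+h_\tau(z,w).
\end{equation}
\item The derivatives with respect to the parameter have rank one,
\begin{equation}\label{g.der}
\partial_\tau g_\tau(z,w)=\frac1\pi\psi_\tau(z)\psi^\sharp_\tau(w),\qquad
\partial_{\bar\tau}g_\tau(z,w)=-\frac1\pi\chi_{\bar\tau}(z)\chi^\sharp_{\bar\tau}(w).
\end{equation}
\item If $|w|<R<|z|<3R$, then, integrating along the ray $s=\bar\tau-\rho z$, $\rho>0$,
\begin{equation}\label{g.ext}
\db_z^{\,q+1}g_\tau(z,w)=\frac1\pi\int_{\bar\tau}^\infty e^{(z+s)\bar z}\chi_s^\sharp(w)\,\dd s .
\end{equation}
\item For each $\eps\in(0,1]$ there is $C>0$, independent of $z,w,\tau$, such that
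\begin{equation}\label{g.est}
|g_\tau(z,w)|\le C\,|e^{\tau(z-w)}|\,\big(|\tau||z-w|\big)^{-\eps}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\in\N_0$, consider the incomplete gamma function on the Riemann surface of the logarithm. Termwise integration gives
\begin{equation}\label{Gamma}
\Gamma(-j,y)=\int_y^{+\infty}e^{-p}p^{-j-1}\,\dd p=-\frac{(-1)^j}{j!}\log y+y^{-j}E_j(y)
\end{equation}
with $E_j$ entire. Also $\Gamma(-j,y)\sim y^{-j-1}e^{-y}$ as $|y|\to\infty$, uniformly for $|\arg y|\le5\pi/4$, see \cite[\S8.11(i)]{DLMF}. Therefore
\begin{equation}\label{Gamma.est}
|\Gamma(-j,y)|\le C|e^{-y}|\,|y|^{-j-\eps},\qquad |\arg y|\le 5\pi/4 .
\end{equation}
Put
\[
\xi=|z-w|^2,\qquad y_1=(\bar w-\tau)(z-w),\qquad y_2=-(z+\bar\tau)(\bar z-\bar w).
\]
The product $y_1y_2=\xi(\tau-\bar w)(\bar\tau+z)$ lies in the sector $|\arg y|<\pi/4$. We choose the arguments so that $|\arg y_1+\arg y_2|<\pi/4$ and define
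\begin{equation}\label{g.def}
\begin{aligned}
g_\tau(z,w)&:=\frac1\pi e^{(z-w)\bar w}\big(I(y_1)+I(y_2)\big),\\
I(y)&:=\int_y^{+\infty}e^{-p}\frac{(\xi+p)^q}{p^{q+1}}\,\dd p=\sum_{j=0}^q\binom qj\xi^j\,\Gamma(-j,y).
\end{aligned}
\end{equation}
By \eqref{Gamma}, the logarithms enter $I(y_1)+I(y_2)$ only through $-\ell(\xi)\log(y_1y_2)$, where $\ell(\xi)=\sum_j\binom qj(-\xi)^j/j!$. Hence $g_\tau$ is single-valued. The quotients
\[
\frac{\xi}{y_1}=\frac{\bar z-\bar w}{\bar w-\tau},\qquad \frac{\xi}{y_2}=-\frac{z-w}{z+\bar\tau}
\]
are real-analytic and bounded, which gives \eqref{g.sing}. To obtain \eqref{g.est}, take $|\arg y_1|\le\pi$ and apply \eqref{Gamma.est}, using that $|y_i|\asymp|\tau||z-w|$ and $|e^{-y_i}|\le C|e^{\tau(z-w)}|$ for $i=1,2$.

The substitutions $p=(\bar w-t)(z-w)$ in $I(y_1)$ and $p=-(z+s)(\bar z-\bar w)$ in $I(y_2)$ yield
\begin{equation}\label{g.int}
g_\tau(z,w)=-\frac1\pi\int_\tau^\infty\psi_t(z)\psi_t^\sharp(w)\,\dd t+\frac1\pi\int_{\bar\tau}^\infty\chi_s(z)\chi_s^\sharp(w)\,\dd s .
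\end{equation}
The paths avoid the poles and go to infinity in directions of exponential decay. For $z\ne w$ they can be kept fixed under small changes of $z$. This proves \eqref{g.der}, and it shows that $L_0g_\tau(\cdot,w)=0$ away from $w$. Together with \eqref{g.sing} and $\partial\db\log|z|^2=\pi\delta_0$, we get $L_0g_\tau(\cdot,w)=\delta_w$.

Finally, $\db^{q+1}\psi_t=0$ and $\db^{q+1}\chi_s=e^{(z+s)\bar z}$. After this differentiation the integrand in \eqref{g.int} is entire in $s$. For $|w|<|z|$ it decays exponentially along the ray in (iii), so \eqref{g.ext} follows.
\end{proof}

For a measure $\nu$ supported in $B_R$, let $G_\tau\nu(z)=\int g_\tau(z,w)\,\dd\nu(w)$. We work in the space $X=C(\overline{B_{2R}})$ with the equivalent norms
\[
\|f\|_\tau:=\sup_{|z|\le2R}|e^{-\tau z}f(z)| .
\]
By \eqref{Frost} and \eqref{g.est} with $\eps=\kappa/4$, the map $z\mapsto g_\tau(z,\cdot)\in L^2(|W|)$ is continuous. Hence $G_\tau W$ maps $L^2(|W|)$ into $C(B_{3R})$, and it is compact in $X$. The same estimates give $\|G_\tau Wf\|_\tau\le C|\tau|^{-\kappa/4}\|f\|_\tau$. So there is $\tau_0>12R$ such that
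\begin{equation}\label{M.def}
M_\tau:=(I+G_\tau W)^{-1}\ \text{ exists and }\ \|M_\tau f\|_\tau\le2\|f\|_\tau,\qquad |\tau|>\tau_0 .
\end{equation}
By \eqref{g.sing}, $M_\tau$ is real-analytic in $\tau$. For $f,\varphi\in X$ we define the bilinear form
\[
Q_\tau(f,\varphi):=\frac1\pi\int\varphi\,M_\tau f\,\dd W,\qquad |Q_\tau(f,\varphi)|\le C\|f\|_\tau\|\varphi\|_{-\tau}.
\]
It follows from \eqref{g.der} that, for a fixed $f\in X$,
\begin{equation}\label{M.der}
(\partial_\tau M_\tau) f=-Q_\tau(f,\psi_\tau^\sharp)\,M_\tau\psi_\tau,\qquad
(\partial_{\bar\tau}M_\tau) f=Q_\tau(f,\chi^\sharp_{\bar\tau})\,M_\tau\chi_{\bar\tau}.
\end{equation}
For $i,j\in\N_0$ and $n\in\N$, let
\begin{equation}\label{D.def}
\begin{gathered}
f_i:=\partial_\tau^i\psi_\tau,\qquad f_j^\sharp:=\partial_{\bar\tau}^j\chi^\sharp_{\bar\tau},\qquad S_{ij}(\tau):=Q_\tau(f_i,f_j^\sharp),\\
D_0:=1,\qquad D_n(\tau):=\det\big(S_{ij}(\tau)\big)_{i,j=0}^{n-1}.
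\end{gathered}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:rank}}

The proof has three steps. In Lemma~\ref{lem:term}, finite rank of $K_k$ is shown to terminate the sequence $\{D_n\}$. In Lemma~\ref{lem:mer}, the termination yields a family of solutions which is meromorphic at $\tau=\infty$. In Lemma~\ref{lem:UC}, such a family is shown to exist only if $W=0$.

\begin{lemma}\label{lem:term}
If $\Rank(K_k)<\infty$, then there is $N\in\N_0$ such that $D_{N+1}(\tau)=0$ for all $|\tau|>\tau_0$.
\end{lemma}

\begin{proof}
Let $\cN=\Ker(L)\subset\cH$. By the assumption and \eqref{P.Fred}, $P^0\cN$ has finite codimension in $\Ker(L_0)$.

Let $U\in\cN$ and put $f=U+G_\tau WU$. Then $L_0f=0$ in $B_{3R}$, so $f$ is smooth and $U$ is continuous there. We denote by $Y$ and $Z$ the closures in $X$ of the restrictions of $\Ker(L_0)$ and $\cN$, respectively. Testing the equation $LU=0$ against $\psi_{-\bar s}\in\Ker(L_0)$ and passing to the closure, we get
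\begin{equation}\label{moments}
\int\chi_s^\sharp\,U\,\dd W=0,\qquad s\in\C,\quad U\in Z .
\end{equation}

We claim that $f\in Y$ for $U\in\cN$. Let $\eta$ be smooth, equal to $0$ near $\supp W$ and to $1$ outside $B_R$. Then $L_0(\eta U)\in C_c^\infty(\C)$, so $\eta U$ is in the domain of every power of $L_0$, and $a^{q+1}(\eta U)\in\cH$ by \eqref{CCR}. For $|z|>R$, the first identity in \eqref{CCR} gives $a^*a^{q+1}U=0$. Thus $a^{q+1}U=e^{|z|^2}\overline{F}$ with $F$ holomorphic and $\int_{|z|>R}|F|^2e^{|z|^2}\dd^2z<\infty$. All Laurent coefficients of $F$ must vanish, so $a^{q+1}U=0$ for $|z|>R$.

By \eqref{g.ext} and \eqref{moments}, also $a^{q+1}G_\tau WU=0$ for $R<|z|<3R$. Hence $a^{q+1}f$ vanishes in this annulus. Since $e^{-|z|^2}a^{q+1}f$ is antiholomorphic in $B_{3R}$, it vanishes identically. Therefore $a^qf$ is holomorphic in $B_{3R}$, and $q!\,f=(a^*)^qa^qf$ by \eqref{CCR}. Approximating $a^qf$ by its Taylor polynomials, we obtain $f\in Y$. We have shown that
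\begin{equation}\label{ZY}
(I+G_\tau W)Z\subset Y .
\end{equation}

Let $\cR$ be the reduced resolvent of $L_0$ at $0$, extended to the dual of the form domain. For $\varphi\in X$, the function $\cR W\varphi-G_\tau W\varphi$ is mapped by $L_0$ to the smooth function $-P^0W\varphi$ in $B_{3R}$. By interior elliptic estimates, its norm in $C^1(\overline{B_{2R}})$ is bounded by a multiple of $\|\varphi\|_X$. Hence $\cR W$ is compact in $X$.

For $U\in\cN$ we have $(I+\cR W)U=P^0U$. The Fredholm operator $I+\cR W$ maps the closed subspace $Z$ onto a closed subspace of $Y$. This subspace contains the restriction of $P^0\cN$, so its codimension in $Y$ is finite. Thus $I+\cR W:Z\to Y$ is Fredholm; let $-N$ be its index. By \eqref{ZY}, $I+G_\tau W:Z\to Y$ is a compact perturbation of it, and this operator is injective by \eqref{M.def}. Consequently $(I+G_\tau W)Z$ has codimension $N$ in $Y$.

The functions $f_0,\dots,f_N$ lie in $Y$, so $M_\tau$ maps a non-trivial linear combination of them into $Z$. By \eqref{moments}, the same combination of the rows $(S_{ij})_{j\ge0}$ is zero. Hence $D_{N+1}(\tau)=0$.
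\end{proof}

\begin{lemma}\label{lem:mer}
Suppose that $D_{N+1}\equiv0$ for some $N\in\N_0$. Then there are $c_j\in X$ with $c_0\neq0$ such that the series
\begin{equation}\label{m.ser}
m_\tau=\sum_{j=0}^\infty c_j\tau^{-j}
\end{equation}
converges in $X$ for all sufficiently large $|\tau|$, and $L(e^{\tau z}m_\tau)=0$ in $B_{2R}$.
\end{lemma}

\begin{proof}
Put $\alpha_i=Q_\tau(f_i,\psi_\tau^\sharp)$ and $\beta_j=Q_\tau(\chi_{\bar\tau},f_j^\sharp)$. By \eqref{M.der},
\begin{equation}\label{S.der}
\partial_\tau S_{ij}=S_{i+1,j}-\alpha_iS_{0j},\qquad \partial_{\bar\tau}S_{ij}=S_{i,j+1}+\beta_jS_{i0},
\end{equation}
and
\begin{equation}\label{closed}
\partial_{\bar\tau}\alpha_0=S_{00}\,Q_\tau(\chi_{\bar\tau},\psi_\tau^\sharp)=-\partial_\tau\beta_0 .
\end{equation}
The norms $\|f_i\|_\tau$ and $\|f_j^\sharp\|_{-\tau}$ are $\BigO(|\tau|^q)$, while $\|\chi_{\bar\tau}\|_\tau$ and $\|\psi_\tau^\sharp\|_{-\tau}$ are $\BigO(|\tau|^{-q-1})$. Hence
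\begin{equation}\label{S.est}
S_{ij}=\BigO(|\tau|^{2q}),\qquad \alpha_0=\BigO(|\tau|^{-1}),\qquad \beta_0=\BigO(|\tau|^{-1}),\qquad \tau\to\infty .
\end{equation}

Let $n\ge0$ be the smallest index with $D_{n+1}\equiv0$. By real-analyticity, $\Omega=\{D_n\neq0\}$ is open and dense in $\{|\tau|>\tau_0\}$. On $\Omega$ the matrix $(S_{ij})_{i,j=0}^n$ has rank $n$. So there are unique real-analytic functions $p_i$ and $\tilde p_j$ on $\Omega$ with
\begin{equation}\label{rows}
S_{nj}=\sum_{i<n}p_iS_{ij},\quad 0\le j\le n,\qquad\qquad S_{in}=\sum_{j<n}\tilde p_jS_{ij},\quad 0\le i\le n ;
\end{equation}
the sums are empty if $n=0$. Apply $\partial_{\bar\tau}$ to the first relation with $j<n$. By \eqref{S.der} and the same relation for the indices $j+1$ and $0$, what remains is $\sum_{i<n}(\partial_{\bar\tau}p_i)S_{ij}=0$. Thus the $p_i$ are holomorphic on $\Omega$. In the same way, the $\tilde p_j$ are antiholomorphic.

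The key point is that, for some $C>0$ and all sufficiently large $|\tau|$,
\begin{equation}\label{D.low}
|D_n(\tau)|\ge|\tau|^{-C}.
\end{equation}
This is trivial for $n=0$, so let $n\geq1$. Differentiating the determinant by rows and by columns and using \eqref{S.der}, \eqref{rows}, we get on $\Omega$
\begin{equation}\label{D.der}
\partial_\tau D_n=(p_{n-1}-\alpha_0)D_n,\qquad \partial_{\bar\tau}D_n=(\tilde p_{n-1}+\beta_0)D_n .
\end{equation}
The form $\alpha_0\,\dd\tau-\beta_0\,\dd\bar\tau$ is closed by \eqref{closed}. Hence it equals $\dd\vartheta+c\,\dd\arg\tau$, with $c\in\C$ and a single-valued real-analytic function $\vartheta$ on $\{|\tau|>\tau_0\}$. By \eqref{S.est}, $\vartheta=\BigO(\log|\tau|)$. For $\Phi:=e^\vartheta D_n$, the relations \eqref{D.der} become
\[
\frac{\dd\Phi}{\Phi}=p_{n-1}\,\dd\tau+\tilde p_{n-1}\,\dd\bar\tau-c\,\dd\arg\tau .
\]
Since $\arg\tau$ is harmonic, $\Phi\,\partial_\tau\partial_{\bar\tau}\Phi=\partial_\tau\Phi\,\partial_{\bar\tau}\Phi$ on $\Omega$, and so for all $|\tau|>\tau_0$.

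Near any point we can write $\Phi(\tau)=\tilde\Phi(\tau,\bar\tau)$, with $\tilde\Phi\not\equiv0$ holomorphic in a bidisc and satisfying the same equation. Near a point where $\tilde\Phi\neq0$, the equation gives
\[
\tilde\Phi(\tau,\sigma)\,\tilde\Phi(\tau',\sigma')=\tilde\Phi(\tau,\sigma')\,\tilde\Phi(\tau',\sigma).
\]
By analytic continuation this holds throughout the bidisc, so $\tilde\Phi(\tau,\sigma)=\Phi_1(\tau)\Phi_2(\sigma)$. Therefore $|\Phi|$ is locally the modulus of a holomorphic function which does not vanish identically.

By \eqref{S.est}, $\log|\Phi|\le C\log|\tau|$ for large $|\tau|$. The mean of $\log|\Phi|$ over the circle $|\tau|=\rho$ is a convex function of $\log\rho$, so its slope is at most $C$. By Jensen's formula, each zero of $\Phi$ increases the slope by at least $1$. Hence $\Phi$ has no zeros near infinity. There $(C+1)\log|\tau|-\log|\Phi|$ is a positive harmonic function, and so it is $\BigO(\log|\tau|)$ by B\^ocher's theorem. This proves \eqref{D.low}.

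By \eqref{D.low}, \eqref{S.est} and Cramer's rule, the $p_i$ are holomorphic and of polynomial growth near infinity. Define
\[
f:=f_n-\sum_{i<n}p_if_i,\qquad U_\tau:=M_\tau f .
\]
The $f_i$ are linearly independent, so $U_\tau\neq0$. From $L_0f=0$ and $U_\tau=f-G_\tau WU_\tau$ we get $LU_\tau=0$ in $B_{2R}$. Since $f$ is holomorphic in $\tau$, it follows from \eqref{M.der} and \eqref{rows} with $j=0$ that
\[
\partial_{\bar\tau}U_\tau=Q_\tau(f,f_0^\sharp)\,M_\tau\chi_{\bar\tau}=0 .
\]
So $e^{-\tau z}U_\tau$ is an $X$-valued holomorphic function near $\tau=\infty$. By \eqref{M.def} it grows at most polynomially. Multiplying it by a suitable integer power of $\tau$, we obtain \eqref{m.ser}.
\end{proof}

\begin{lemma}\label{lem:UC}
If there is a family $m_\tau$ as in Lemma~\ref{lem:mer}, then $W=0$.
\end{lemma}

\begin{proof}
The equation for $m_\tau$ in $B_{2R}$ reads
\begin{equation}\label{m.eq}
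(\bar z-\tau-\partial)\,\db m_\tau+(W-q)m_\tau=0 .
\end{equation}
The coefficients of $\tau^1$ and $\tau^0$ give
\begin{equation}\label{W.c}
\db c_0=0,\qquad c_0W=\db c_1+qc_0 .
\end{equation}
The zeros of the holomorphic function $c_0$ are isolated. Let $B'=\{z\in B_{2R}:c_0(z)\neq0\}$. Since $W$ has no atoms, it suffices to prove that $W=0$ on $B'$.

We first show that $W$ is smooth on $B'$. Let $\tau$ run over a fixed large circle; the bounds below are uniform in $\tau$. By \eqref{m.eq}, $e^{\tau z-|z|^2}\db m_\tau$ is the sum of an antiholomorphic function and a term bounded by a multiple of $\int|z-w|^{-1}\dd|W|(w)+1$. For $p>2$, the H\"older inequality and \eqref{Frost} yield
\[
\Big(\int\frac{\dd|W|(w)}{|z-w|}\Big)^p\le C\int\frac{\dd|W|(w)}{|z-w|^{p(1-\kappa/2)}} .
\]
The right-hand side is locally integrable if $p$ is close to $2$. The antiholomorphic terms are bounded as distributions, hence locally uniformly. Thus $\db m_\tau$ is bounded in $L^p_{\rm loc}$ for some $p>2$.

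As $c_1=\frac1{2\pi\ii}\oint m_\tau\,\dd\tau$, \eqref{W.c} shows that $W\in L^p_{\rm loc}(B')$. Now let $H^{l,p}$ denote the Sobolev spaces. If $W\in H^{l,p}_{\rm loc}(B')$ for some $l\geq0$, then \eqref{m.eq} bounds $m_\tau$ in $H^{l+2,p}_{\rm loc}(B')$, and \eqref{W.c} gives $W\in H^{l+1,p}_{\rm loc}(B')$. By induction, $W\in C^\infty(B')$. Moreover, on a larger circle $\mathbb T$ in the $\tau$-plane, the series \eqref{m.ser} converges in $C^\infty(B')$.

Put $b_\tau:=\db^{q+1}m_\tau=\sum_jb^{(j)}\tau^{-j}$ for $\tau\in\mathbb T$. Applying $\db^q$ to \eqref{m.eq} and \eqref{W.c}, we obtain on $B'$
\begin{equation}\label{b.eq}
\partial b_\tau=(\bar z-\tau)b_\tau+\db^q(Wm_\tau),\qquad c_0\,\db^qW=b^{(1)} .
\end{equation}
The second relation holds also for $q=0$, by \eqref{W.c}. For $|z|>R$ we have $W=0$, and the first relation gives $b^{(j+1)}=(\bar z-\partial)b^{(j)}$. Since $b^{(0)}=0$, it follows that $b_\tau=0$ there.

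Consider the smooth function
\[
\mathbf u:=\big(W,\db W,\dots,\db^{q-1}W,\ \overline{b_\tau}\,\big):B'\to\C^q\oplus L^2(\mathbb T);
\]
for $q=0$ it has only the last component. It vanishes for $|z|>R$. As $|b^{(1)}|\le C\|b_\tau\|_{L^2(\mathbb T)}$, the relations \eqref{b.eq} and the Leibniz rule imply
\begin{equation}\label{u.ineq}
\|\db\mathbf u\|\le C\|\mathbf u\|\qquad\text{locally uniformly on } B' .
\end{equation}

Let $\phi=|z|^2+\log|c_0|$, so that $\partial\db\phi=1$ on $B'$. In $L^2(e^{\lambda\phi}\dd^2z)$, $\lambda>0$, the formal adjoint of $\db$ is $\db^*=-\partial-\lambda\partial\phi$, and $[\db^*,\db]=\lambda$. This gives the classical Carleman inequality
\[
\lambda\int\|\mathbf v\|^2e^{\lambda\phi}\,\dd^2z\le\int\|\db\mathbf v\|^2e^{\lambda\phi}\,\dd^2z
\]
for smooth $\mathbf v$ with compact support in $B'$. We apply it to $\mathbf v=\eta\mathbf u$, where $\eta$ is a smooth cut-off equal to $0$ for $|c_0|\le\delta/2$ and to $1$ for $|c_0|\ge\delta$. By \eqref{u.ineq},
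\[
(\lambda-C_\delta)\int\|\eta\mathbf u\|^2e^{\lambda\phi}\,\dd^2z\le C_\delta\,e^{\lambda(R^2+\log\delta)},
\]
with $C_\delta$ independent of $\lambda$. Letting $\lambda\to\infty$, we see that $\eta\mathbf u=0$ where $\phi>R^2+\log\delta$. Letting $\delta\to0$, we get $\mathbf u=0$ on $B'$. Hence $W=0$ on $B'$; for $q=0$ this follows from the second relation in \eqref{b.eq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
If $\Rank(K_k)<\infty$ for some $k$, then Lemmas~\ref{lem:term}, \ref{lem:mer} and \ref{lem:UC} give $W=0$, that is, $V=0$.
\end{proof}

\section{Perturbations by real and dissipative potentials}

\subsection{Compactly supported potentials}

We use two theorems of Lidskii, see \cite[Chap.~III, \S8 and Chap.~V, \S2]{GK}. The trace of a trace class operator is the sum of its eigenvalues. If in addition its imaginary part is non-negative, then its root vectors, including the kernel, form a complete system.

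\begin{theorem}\label{thm:split}
Let $V\neq0$ satisfy \eqref{asm:V} and let $\Im V\ge0$ or $\Im V\le0$; in particular, $V$ may be any real measure satisfying \eqref{asm:V}. Then every Landau level $\mu_k$ is the limit of a sequence of eigenvalues of $T$ different from $\mu_k$, and the root vectors of $K_k$ are complete in $\Ran(P_k)$. If moreover $V\in L^r(\R^2)$ for some $r>1$, then the root vectors of $T$ are complete in $L^2(\R^2)$.
\end{theorem}

\begin{proof}
Passing to the adjoint if necessary in the arguments below, we may assume that $\Im V\ge0$. For $u\in\Ran(P_k)$,
\[
\Im\langle K_ku,u\rangle=\int|u|^2\,\dd(\Im V)\ge0 .
\]
Let $\{\tilde e_n\}$ be the orthonormal basis of $\Ran(P_k^0)$ corresponding to \eqref{basis}. Then
\[
P_k^0K_ku=\sum_{n}v(u,\tilde e_n)\,\tilde e_n,\qquad |v(u,\tilde e_n)|\le C\|u\|\sup_{\supp V}|\tilde e_n|\le\frac{C^{n+1}}{\sqrt{n!}}\,\|u\| .
\]
So $P_k^0K_k$ is of trace class, and by \eqref{P.Fred} so is $K_k$. Hence its root vectors are complete.

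Suppose that $\mu_k$ is an isolated point of $\sigma(T)$. After decreasing $r_k$, we have $\sigma(K_k)=\{0\}$, so the trace of $K_k$ is zero. As $\Im K_k\ge0$, this forces $\Im K_k=0$. Then $K_k$ is self-adjoint and quasinilpotent, so $K_k=0$. This contradicts Theorem~\ref{thm:rank}.

Finally, let $V\in L^r(\R^2)$. Since $\supp V$ is compact, we may assume that $r<\infty$. By \cite[Thm.~3.2]{MS}, the ranges of $P_k$, $k>N_0$, taken with $r_k=1$, and the range of the Riesz projection of a bounded part of $\sigma(T)$ span a dense subspace. By Lemma~\ref{lem:T}, the latter range is a sum of finitely many root subspaces and finitely many spaces $\Ran(P_k)$ with suitable $r_k$. The completeness in $L^2(\R^2)$ follows.
\end{proof}

\subsection{Slowly decaying potentials}

The Riesz property in \cite{MS} holds for all $V\in L^r(\R^2)$, $1<r<\infty$. Theorems~\ref{thm:rank} and \ref{thm:split} do not extend to this whole class.

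\begin{theorem}\label{thm:slow}
There is a real radial $V\in C^\infty(\R^2)$, $V\ne0$, with $V(x)=\BigO(|x|^{-1/2})$ as $|x|\to\infty$, for which $K_2=0$. In particular, $V\in L^r(\R^2)$ for all $r>4$, and $\mu_2=3$ is an isolated point of $\sigma(T)$.
\end{theorem}

\begin{proof}
For a small $\delta>0$, let $\phi=\phi(\rho)$, $\rho=|z|$, be the smooth radial solution of $\partial\db\phi=1-e^\phi$ with $\phi(0)=\delta$. Thus
\[
\phi''+\frac{\phi'}{\rho}+4(e^\phi-1)=0,\qquad \phi(0)=\delta,\quad \phi'(0)=0 .
\]
The energy $E=\frac12\phi'^2+4(e^\phi-1-\phi)$ satisfies $E'=-\phi'^2/\rho\le0$. Hence $\phi$ is global and $|\phi|+|\phi'|\le C\delta$. For large $\rho$, the function $\tilde E=E+\phi\phi'/(2\rho)$ is comparable with $\phi^2+\phi'^2$, and
\[
\tilde E'=-\frac1\rho\Big(\frac12\phi'^2+2\phi(e^\phi-1)\Big)-\frac{\phi\phi'}{\rho^2}=-\frac{\tilde E}{\rho}\Big(1+\BigO\big(|\phi|+\rho^{-1}\big)\Big).
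\]
For small $\delta$ this first gives $\tilde E=\BigO(\rho^{-1/2})$. The error term is then integrable against $\dd\rho/\rho$, so $\tilde E=\BigO(\rho^{-1})$ and $\phi=\BigO(\rho^{-1/2})$.

Put $V=2(1-e^\phi)$ and $k=2$, so that $L=a^*a-e^\phi$. For an entire function $F\in\cH$, let
\[
U_F:=a^*F-(\partial\phi)F\in\cH .
\]
Then $aU_F=(1-\partial\db\phi)F=e^\phi F$ and $a^*(e^\phi F)=e^\phi U_F$. Hence $U_F\in\Ker(L)$.

The map $F\mapsto a^*F$ is unitary from the entire functions in $\cH$ onto $\Ker(L_0)$. If $\delta$ is so small that $\|\partial\phi\|_{L^\infty}<1$, then $F\mapsto P^0U_F$ is onto as well. Therefore $P_2^0$ maps $\Ker(T-\mu_2)$ onto $\Ran(P_2^0)$. On the other hand, for $r_2=1$ and small $\delta$ we have $\|P_2-P_2^0\|<1$, so $P_2^0$ is injective on $\Ran(P_2)$. Since $\Ker(T-\mu_2)\subset\Ran(P_2)$, these two spaces coincide, and $K_2=0$.
\end{proof}

\end{document}
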